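# Kähler-Ricci flow without curvature decay assumptions

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

In [N-T1], Ni and Tam investigated the Kähler-Ricci flow
$$\frac{\partial}{\partial t}g_{\alpha\bar\beta}=-R_{\alpha\bar\beta},\qquad g(0)=g_0,\tag{0.1}$$
on a complete noncompact Kähler manifold $(M^m,g_0)$ whose holomorphic bisectional curvature is bounded and nonnegative. Let $k(x,r)$ be the average of the initial scalar curvature $\mathcal R_0$ over the ball $B_0(x,r)$. Shi [Sh] had obtained a long time solution, with bounded curvature on finite time intervals, under the assumption
$$k(x,r)\le C(1+r)^{-\theta}\quad\text{for all }x,r\text{ and some }\theta>0.\tag{0.2}$$
Ni and Tam weakened this to $k(x,r)\le k(r)$ with $k(r)\to0$. Their main theorem concerns $F(x,t)=\log\big(\det g(x,t)/\det g_0(x)\big)$ and $\mathfrak m(t)=\inf_M F(\cdot,t)$. It states that
$$-F(x,t)\ge C^{-1}\int_0^{\sqrt t}sk(x,s)\,ds,\qquad -\mathfrak m(t)\le C\int_0^{\sqrt{Ct(1-\mathfrak m(t))}}sk(s)\,ds.\tag{0.3}$$

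Flows with unbounded curvature were later constructed under rotational symmetry [C-L-T] and under noncollapsing [L-T]. The recent preprint [O] proves Yau's uniformization conjecture. On the way it constructs a complete long time solution whenever the bisectional curvature is strictly positive, as conjectured in [Z], with $-F(x,t)\le C_x(1+t)$. Like the decay estimate $k(x,r)\le C_x/r$ of [C-Z, N-T2], this bound is not uniform in $x$, so it does not show that bounded curvature stays bounded. Uniqueness among all complete solutions is known under further hypotheses on $g_0$, such as bounded Ricci curvature [H-P].

Here we replace (0.3) by matching pointwise bounds which need neither bounded curvature nor decay. We also show that, for bounded curvature, (0.2) is automatic unless there is a compact factor.

Throughout, $(M^m,g_0)$ is a connected complete noncompact Kähler manifold with nonnegative bisectional curvature. By [N-T2, Theorem 0.4], its universal cover splits holomorphically and isometrically as
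$$\widetilde M=N\times M'.\tag{0.4}$$
Here $N$ is compact and simply connected, while $M'$ carries a strictly plurisubharmonic function and satisfies $k(o,r)\le C_o/r$ at each fixed point $o$. If the bisectional curvature is positive somewhere, then $N$ is a point. Let $T_*$ be the maximal existence time of the flow on $N$. It is infinite exactly when $N$ is a point. Put
$$k^*(x,r)=\sup_{s\ge r}k(x,s),\qquad \rho(x,t)=\inf\{r\ge\sqrt t:\ t\,k^*(x,r)\le1\},$$
$$I(x,t)=\int_0^{\rho(x,t)}sk(x,s)\,ds.$$
A *complete solution* is a smooth family of complete Kähler metrics satisfying (0.1), with no curvature condition imposed.

**Theorem 0.1.** *(a) There is a complete solution on $M\times[0,T_*)$ with nonnegative bisectional curvature. Every complete solution is a restriction of it.*

*(b) There is a constant $C$ depending only on $m$ such that, for all $x\in M$ and $0<t<T_*$,*
$$C^{-1}I(x,t/C)\le -F(x,t)\le C\big(1+I(x,Ct)\big),\qquad \mathcal R(x,t)\le C\,\frac{\rho(x,Ct)^2}{t^2}.$$

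**Theorem 0.2.** *Suppose that $\mathcal R_0\le1$ and that $N$ is a point. Then for every $0<\theta<\frac12$ there is a constant $C=C(m,\theta)$ such that*
$$k(x,r)\le C(1+r)^{-\theta},\qquad \mathcal R(x,t)\le C(1+t)^{2/\theta-2}$$
*for all $x\in M$, $r>0$ and $t\ge0$.*

Applying Theorem 0.2 to $M'$ shows that Shi's bounded curvature solution always lives exactly until $T_*$. In particular, the decay hypotheses in the long time existence theorems of [Sh] and [N-T1] can be dropped when the bisectional curvature is positive at one point. The cigar soliton shows that $\theta$ cannot exceed $1$. We have not reached the range $\frac12\le\theta\le1$. Corollary 3.1 shows that (0.2) with $\theta=1$ is equivalent to a curvature bound uniform in time.

For strictly positive curvature, the existence statement in Theorem 0.1(a) is due to [O]. Our proof is different and does not use that paper. We use [O] only in Corollary 3.2, which extends its uniformization theorem to nonnegative curvature.

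The construction follows the extension scheme of Hochard [Ho] and Simon-Topping [S-T], used in the Kähler case in [L-T]. In place of noncollapsing we use the quantity $\mathcal R+|\nabla u|^2$ of [N-T1], where $u$ is now only an approximate subsolution of the Poincaré-Lelong equation. Theorem 0.2 comes from a two-point maximum principle of the kind used in [A-C], combined with the comparison behind Liu's three circle theorem [Liu].

The subsolution is constructed in §1 and the flow in §2. Theorem 0.1 is proved in §3 and Theorem 0.2 in §4.

## §1 Subsolutions of the Poincaré-Lelong equation

We write $\omega=ig_{\alpha\bar\beta}dz^\alpha\wedge d\bar z^\beta$, $\Delta f=g^{\alpha\bar\beta}f_{\alpha\bar\beta}$ and $|\nabla f|^2=g^{\alpha\bar\beta}f_\alpha f_{\bar\beta}$. Lengths are measured with $g_{\alpha\bar\beta}dz^\alpha d\bar z^\beta$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $m$, while $C_o$ may also depend on $g_0$ and a base point $o$.

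In this section everything refers to $g_0$. Let $H(x,y,s)$ be the heat kernel of $\partial_s-\Delta_0$, and let $d=d(x,y)$. We use the Gaussian bounds [L-Y, SC]
$$C^{-1}e^{-4d^2/3s}\le V(x,\sqrt s)H\le Ce^{-4d^2/5s},\qquad \sqrt s\,|\nabla H|+s|\partial_sH|\le CH(x,y,2s),\tag{1.1}$$
and the estimates of Cao-Ni [C-N] and Kotschwar [K],
$$i\partial\bar\partial\log H\ge-\omega_0/s,\qquad s|\nabla\log H|^2\le C(1+d^2/s).\tag{1.2}$$
None of these requires bounded curvature. Define
$$w(x,s)=\int_MH(x,y,s)\mathcal R_0(y)\,dV_0(y),\qquad\Psi(x,s)=\int_0^sw(x,s')\,ds'.$$
By (1.1) and volume comparison,
$$C^{-1}k(x,\sqrt s)\le w(x,s)\le C\int_1^\infty e^{-c\xi^2}k(x,\xi\sqrt s)\,d\xi.\tag{1.3}$$
The lift of $w$ to $\widetilde M$ is the sum of the corresponding functions on $N$ and $M'$. Hence $w$ and $k^*$ are finite by (0.4) and (1.3). Both $w$ and $\Psi$ are smooth on $M\times[0,\infty)$. Moreover, $\Psi$ is the smallest nonnegative supersolution of $(\partial_s-\Delta_0)f=\mathcal R_0$.

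**Lemma 1.1.**

(i) *$C^{-1}\int_0^rsk(x,s)\,ds\le\Psi(x,r^2)\le C\int_0^rsk(x,s)\,ds+Cr^2k^*(x,r)$.*

(ii) *$0\le \mathrm{Ric}_0+i\partial\bar\partial\Psi\le w\,\omega_0$.*

(iii) *$s\,w(x,s)$ is nondecreasing in $s$.*

(iv) *For $o\in M$, $r_0>0$ and $d_0=d(o,x)$,*
$$s\,w(x,s)\le Ck^*(o,r_0)\,(s+r_0^2+d_0^2),\tag{1.4}$$
$$w(x,s)\le\max\mathcal R_N+C_o(1+d_0+\sqrt s)/s.\tag{1.5}$$

*Proof.* Part (i) follows by integrating (1.3).

For (ii) we use [N-T3, Theorem 4.1]: a closed real $(1,1)$-form whose norm has average $o(r^2)$ on $B(o,r)$ is the initial value of a closed solution $\eta$ of the Hodge heat equation. Apply this to $\mathrm{Ric}_0$. The solution is constructed there as a limit of solutions of Dirichlet problems with cut-off data. Hence $\eta\ge0$ (see [N-T3, §5]) and $\operatorname{tr}\eta=w$. Since $\eta$ is closed, $\partial_s\eta=i\partial\bar\partial w$. Thus $\eta=\mathrm{Ric}_0+i\partial\bar\partial\Psi$.

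Part (iii) is Ni's monotonicity [N]. The Bianchi identity and (1.2) give
$$\partial_sw=\int\mathcal R_0\,\Delta H=\int\langle\mathrm{Ric}_0,i\partial\bar\partial H\rangle\ge-w/s.$$
A cut-off $\chi$ in this integration by parts produces the error $O(\int|\nabla\chi||\nabla H|\mathcal R_0)$, which tends to zero by (1.1).

For (iv), put $\bar s=s+r_0^2+d_0^2$. Then (iii), (1.3) and volume comparison give
$$sw(x,s)\le\bar s\,w(x,\bar s)\le C\bar s\,k^*(o,\sqrt{\bar s}).$$
This proves (1.4). Applied on $M'$ with $r_0=1$, it proves (1.5). ∎

**Lemma 1.2.** *Fix $o\in M$ and $r_0>0$, and let $\kappa=k^*(o,r_0)$. There is a smooth function $\sigma$ with*
$$r_0^2+d_0^2\le\sigma\le C(r_0^2+d_0^2),\qquad|\nabla\sigma|^2\le C\sigma,\qquad i\partial\bar\partial\sigma\le C\omega_0.$$
*The function $u_0(x)=-\Psi(x,\sigma(x))\le0$ satisfies*
$$i\partial\bar\partial u_0\ge\mathrm{Ric}_0-\kappa_1\omega_0,\qquad\kappa_1=C\kappa.\tag{1.6}$$

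*Proof.* By (1.1) and (1.2) we may take
$$\sigma=2r_0^2\big(C-\log[V(o,r_0)H(o,\cdot,r_0^2)]\big).$$
Evaluating at $s=\sigma(x)$ after differentiation, we have
$$-i\partial\bar\partial u_0=i\partial\bar\partial\Psi+i\partial w\wedge\bar\partial\sigma+i\partial\sigma\wedge\bar\partial w+w_s\,i\partial\sigma\wedge\bar\partial\sigma+w\,i\partial\bar\partial\sigma.$$
For this value of $s$, (1.1) and (1.4) give $w+\sqrt s|\nabla w|+s|w_s|\le C\kappa$. Now apply Lemma 1.1(ii). ∎

## §2 Existence via a local maximum principle

The aim of this section is the following result.

**Theorem 2.1.** *There is $\epsilon_0=\epsilon_0(m)>0$ with the following property. If $\kappa=k^*(o,r_0)$ and $T\kappa\le\epsilon_0$, then (0.1) has a complete solution on $M\times[0,T]$ with nonnegative bisectional curvature, and*
$$t\,\mathcal R(x,t)\le C\big(1+\kappa(r_0^2+d_0^2(x))\big).$$

Enlarging $r_0$ to $\sqrt{T/\epsilon_0}$ if necessary, we may assume $T\le\epsilon_0r_0^2$. We take $\epsilon_0$ so small that $\kappa_1T\le\frac12$. With $\Box=\partial_t-\Delta_{g(t)}$, we shall solve
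$$\partial_t\omega=-\mathrm{Ric},\qquad\Box u=0\tag{2.1}$$
with initial values $g_0$ and the function $u_0$ of Lemma 1.2. Recall that $\Box\mathcal R=|\mathrm{Ric}|^2$, and that $\Box f=0$ implies
$$\Box|\nabla f|^2=-\|f_{\alpha\beta}\|^2-\|f_{\alpha\bar\beta}\|^2,\qquad\Box|\nabla f|\le0\ \text{ where }\nabla f\ne0.\tag{2.2}$$

We begin with an extension lemma which does not involve the injectivity radius.

**Lemma 2.1.** *There are $K>1$ and $0<\mu<1$, depending only on $m$, with the following property. Let $(g,u)$ solve (2.1) on $U\times[-1,0]$ with $|Rm|+|\nabla u|^2\le1$. Let $E$ be a compact set whose closed $1$-neighborhood for $g(0)$ is compact in $U$. Then on a neighborhood of $E$ the solution extends smoothly up to time $\mu$, and there*
$$|Rm|+|\nabla u|^2+|\nabla^2u|\le K/2\qquad(0\le t\le\mu).$$

*Proof.* Shi's local estimates and interior estimates for the heat equation bound all covariant derivatives of $Rm$ and $\nabla u$ at $t=0$ on the $\frac34$-neighborhood of $E$. As charts we use the local diffeomorphisms $\exp_x$ on balls of radius $c$ in the tangent spaces. In these charts $g(0)$ and the complex structure have bounded derivatives of all orders.

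Mollifying a Lipschitz cut-off through these maps gives $0\le\chi\le1$ with bounded derivatives, equal to $1$ on the $\frac14$-neighborhood of $E$ and supported in the $\frac12$-neighborhood. The Hermitian metric $\hat\omega=\chi^{-2}\omega(0)$ on $\{\chi>0\}$ is complete. In the charts of radius $c\chi(x)$, rescaled by $\chi(x)^{-1}$, it is uniformly equivalent to the Euclidean metric. In the same charts $\hat\omega$, $\mathrm{Ric}(0)$ and $i\partial\bar\partial u(0)$ have bounded derivatives of all orders.

Schauder theory in these charts and the contraction mapping principle therefore solve
$$\phi_t=\log\frac{\hat\omega(t)^m}{\hat\omega^m},\qquad\hat\omega(t)=\hat\omega-t\,\mathrm{Ric}(0)+i\partial\bar\partial\phi,\qquad\phi(0)=0,$$
for a time $\mu(m)$, with $\frac12\hat\omega\le\hat\omega(t)\le2\hat\omega$. Next solve the linear equation
$$y_t=\operatorname{tr}_{\hat\omega(t)}i\partial\bar\partial(u(0)+y),\qquad y(0)=0.$$
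Each derivative of $\phi$ and $y$ is bounded in terms of $m$ and its order. In the interior of $\{\chi=1\}$, the pair $(\hat\omega(t),u(0)+y)$ solves (2.1). It joins the given solution smoothly, since the equations determine all time derivatives at $t=0$. ∎

Three more constants depending only on $m$ will be fixed, in the order $A$, $L\ge1$, $\epsilon_0$. For $r\ge r_0$ put
$$\Lambda=1+\kappa r^2,\qquad a=e^L\Lambda,\qquad\lambda(t)=\sqrt{a/t}.$$
Then $aT\le2e^L\epsilon_0r^2$. Since $\epsilon_0$ is chosen last, $\sqrt{aT}/r$ will be as small as we need.

Consider a continuous family of Riemannian metrics $g(t)$ on $M$, $0\le t\le\tau\le T$, equal to $g_0$ at $t=0$ and outside a compact set. Let $d_t$ be the distance from $o$. For $r/2\le R\le r$ set
$$D(x,t)=d_t(x)+2A\sqrt{at},\qquad\mathcal P=\mathcal P(R,\tau)=\{(x,t):0\le t\le\tau,\ D(x,t)\le R\}.$$
We call $(g,u)$ *admissible* on $\mathcal P$ if, on a neighborhood of $\mathcal P$ in $M\times[0,\tau]$, it is a smooth Kähler solution of (2.1) with initial value $(g_0,u_0)$, and
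$$|Rm|+|\nabla u|^2+|\nabla^2u|\le K\lambda^2\quad\text{on }\mathcal P.\tag{2.3}$$

For an admissible pair, a minimal geodesic from $o$ to a point of $\mathcal P$ lies in $\mathcal P$. The second variation formula [H2, §17] and Laplacian comparison give, in the barrier sense,
$$\partial_td_t\ge-C_0\lambda,\qquad\Delta d_t\le C_0(\lambda+1/d_t),\tag{2.4}$$
with $C_0=C_0(m)$.

To measure the failure of positivity, let
$$\beta=i\partial\bar\partial u-\mathrm{Ric}+\kappa_1(\omega+t\,\mathrm{Ric}),\qquad Z=(Rm,\beta).$$
Each of the three terms of $\beta$ solves the Lichnerowicz heat equation. In an evolving unitary frame, therefore, $\Box Z$ is a quadratic expression in $Z$. Its second component is $R_{\gamma\bar\delta p\bar q}\beta_{q\bar p}$.

Let $\mathcal C$ be the convex cone of pairs with nonnegative bisectional curvature and $\beta\ge0$. The corresponding ODE preserves $\mathcal C$. For the first component this is the theorem of Bando and Mok [M]. For the second it is seen by diagonalizing $\beta$.

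Put $\ell=\operatorname{dist}(Z,\mathcal C)$. By (1.6), $\ell=0$ at $t=0$. As in [H1], pair $Z$ with the parallel extension of the outer normal at the nearest point of $\mathcal C$. This gives, in the barrier sense where $\ell>0$,
$$\Box\ell\le z\ell,\qquad z=C|Z|\le C_0\lambda^2,\tag{2.5}$$
after enlarging $C_0$. The function $z$ is bounded on the compact set $\mathcal P$.

We have $\mathrm{Ric}\ge-C\ell\omega$ and $|Rm|\le C(|\mathcal R|+\ell)$. The trace of $\beta$ gives $\mathcal R\le C(|\Delta u|+\kappa_1+\ell)$. Hence, for some $\Gamma=\Gamma(m)\ge1$,
$$|\mathrm{Ric}|^2+\mathcal R^2\le\Gamma\big(\|u_{\alpha\bar\beta}\|^2+\kappa_1^2+\ell^2\big).\tag{2.6}$$
Consequently $Q=\mathcal R+\Gamma|\nabla u|^2$ satisfies
$$\Box Q\le\Gamma(\kappa_1^2+\ell^2),\qquad|Rm|+|\nabla u|^2\le C(Q_++\ell).\tag{2.7}$$

Now fix $A=8C_0+6$. By (2.4), $D$ decreases as $t$ decreases. So $(x,t)\in\mathcal P$ implies $\{x\}\times[0,t]\subset\mathcal P$ and $d_0(x)\le r$.

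**Lemma 2.2.** *Let $(g,u)$ be admissible on $\mathcal P$. Let $\varrho(t)=R_1-A\sqrt{at}$ be positive on $[t',t'']$, and suppose that*
$$\mathcal Q=\{t'\le t\le t'',\ d_t\le\varrho(t)\}\subset\mathcal P.$$
*Put $b=2e^{-\lambda\varrho}\cosh(\lambda d_t)$, so that $b\le2e^{-\lambda(\varrho-d_t)}$. Let $v$ be continuous on $\mathcal Q$, with $v(\cdot,t')\le0$ and $v\le\Theta/t$ for a constant $\Theta>0$. If*
$$\Box v\le zv+\Theta\lambda^2b/t$$
*in the barrier sense wherever $v>0$, then $v\le\Theta b/t$ on $\mathcal Q$.*

*Proof.* We have $\varrho'=-A\lambda/2$, $\lambda'<0$ and $d_t\le\varrho$. So (2.4) gives
$$\partial_tb\ge(A/2-C_0)\lambda^2b,\qquad\Delta b\le(1+2C_0)\lambda^2b.$$
Since $1/t\le\lambda^2$, it follows that $\Box(b/t)\ge(z+\lambda^2)b/t$. Also $b\ge1$ where $d_t=\varrho$.

Take $\gamma>\sup z$ and $\epsilon>0$. The function $v-\Theta b/t-\epsilon e^{\gamma t}$ is negative near $t=t'$ and on the lateral boundary. The differential inequalities exclude a first interior zero. Let $\epsilon\to0$. ∎

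The next lemma improves (2.3) at a distance of only $L/\lambda$ from the lateral boundary. This is why the losses in the extension scheme will be summable.

**Lemma 2.3.** *There is $C_*=C_*(m)$, independent of $L$ and $\epsilon_0$, such that every admissible pair satisfies on $\mathcal P$*
$$\ell\le C_*\lambda^2e^{-\lambda(R-D)},\qquad|d_t-d_0|\le C_*\sqrt{at},\tag{2.8}$$
$$|Rm|+|\nabla u|^2\le C_*\lambda^2\big(e^{-L}+e^{-\lambda(R-D)}\big).\tag{2.9}$$

*Proof.* All constants in this proof are independent of $L$ and $\epsilon_0$.

*Step 1: positivity and distances.* Fix $0<t_*\le\tau$. Apply Lemma 2.2 to $\ell$ on $[0,t_*]$, with $R_1=R-A\sqrt{at_*}$ and $\Theta=Ca$. It gives
$$\ell\le C\lambda^2b\quad\text{on }\mathcal Q.\tag{2.10}$$
At $t=t_*$ this is the first inequality of (2.8). It implies that $\int\ell\le C\lambda$ along any minimal geodesic from $o$ in $\mathcal P$. So the upper time derivative of $d_t$ is at most $C\lambda$. Together with (2.4), this gives $|d_t-d_0|\le C_1\sqrt{at}$.

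*Step 2: interior cylinders.* Fix $0<t_1\le\tau/2$ and put
$$\delta=\sqrt{at_1},\qquad C_2=10(C_1+A+1),\qquad B_j=\{d_0\le R-jC_2\delta\}\quad(1\le j\le7).$$
By Step 1 and continuity in time, $B_1\times[0,2t_1]\subset\{D\le R-\delta\}$. On this set
$$\ell\le C\lambda^2e^{-\lambda\delta}\le C/\delta^2\le C/t_1.$$
Next use Lemma 2.2 with $R_1=R-(j+\frac12)C_2\delta$. Then $\mathcal Q$ lies over $B_j$, and $\varrho-d_t\ge\delta$ on $B_{j+1}$. Since $\lambda\delta=a\sqrt{t_1/t}$, we have $a^3(t_1/t)e^{-\lambda\delta}\le C$ for $t\le2t_1$. This proves the following statement for $[t',t'']\subset[0,2t_1]$.

$(*)$ *Suppose that on $B_j\times[t',t'']$ we have $v(\cdot,t')\le0$, $v\le Ca^3t_1/t$, and $\Box v\le0$ where $v>0$. Then $v\le C'(m)$ on $B_{j+1}\times[t',t'']$.*

*Step 3: a supersolution.* On $B_1\times[0,t_1]$ define
$$S(x,t)=C_3+\frac1{t_1}\Big(mt+\int_t^{t_1}(t_1-s)\mathcal R(x,s)\,ds\Big).$$
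Since $\mathcal R\ge-C/t_1$, we can choose $C_3$ so that $S\ge1$. This is a variant of the quantity used by Tian-Zhang [T-Z].

Using $i\partial\bar\partial\mathcal R=\partial_t\mathrm{Ric}$ and integrating by parts in time, we get
$$t_1\,i\partial\bar\partial S=\omega(t)-\omega(t_1)-(t_1-t)\mathrm{Ric}.$$
Hence
$$\Box S=t_1^{-1}\operatorname{tr}_{\omega(t)}\omega(t_1)\ge0,\qquad S(\cdot,t_1)=C_3+m,\qquad S\le Ca\sqrt{t_1/t},\tag{2.11}$$
where the last bound follows from (2.3). We claim that $S_0=S(\cdot,0)$ satisfies
$$\Psi(x,s)\le S_0(x)+Cs/t_1\qquad(x\in B_3,\ s>0).\tag{2.12}$$

Choose a smooth domain $B_2\subset\Omega\subset B_1$. Let $w^\Omega$ solve the heat equation of $g_0$ on $\Omega$, with initial value $\mathcal R_0$ and zero boundary value. At $t=0$, (2.11) says that $\Delta_0S_0\le m/t_1-\mathcal R_0$. So the maximum principle gives
$$\int_0^sw^\Omega\,ds'\le S_0+ms/t_1.$$
The difference $w-w^\Omega$, extended by zero to $s<0$, is a nonnegative solution of the heat equation on $\Omega\times\mathbb R$. For $x\in B_3$, the local Harnack inequality [L-Y] on $B_0(x,\delta)$ and (1.4) give
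$$(w-w^\Omega)(x,s)\le Cw(x,s+\delta^2)\le C(\kappa+\Lambda/\delta^2)\le C/t_1.$$
This proves (2.12).

*Step 4: a decomposition of $u$.* Choose a smooth domain $B_4\subset\Omega'\subset B_3$, and a cut-off $\chi$ supported in $\Omega'$ and equal to $1$ on $B_4$. Solve $\Box h=0$ on $\Omega'\times[0,2t_1]$, with zero boundary value and $h(\cdot,0)=\chi\Psi(\cdot,t_1)$.

By (2.11) and (2.12), $0\le h\le CS$ for $t\le t_1$. Hence $h\le C$ for $t\ge t_1$. The interior gradient estimate on parabolic balls of radius $c/\lambda$ then gives
$$\sqrt{t_1}\,|\nabla h|\le Ca^{3/2}t_1/t\quad\text{on }B_5\times(0,2t_1].\tag{2.13}$$

Let $q=u+h$. It solves the heat equation and also satisfies (2.13). On $B_5$ its initial value is $-\int_{t_1}^{\sigma}w\,ds$. By (1.1), (1.4) and Lemma 1.2,
$$|\nabla q|(x,0)\le C\kappa r+C\int_{t_1}^{Cr^2}s^{-1/2}w(x,2s)\,ds.$$
For $s\ge\Lambda t_1$ we use $sw(x,2s)\le C\Lambda$, which follows from (1.4). For $s\le\Lambda t_1$ we use Lemma 1.1(iii) and (2.12):
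$$sw(x,2s)\le C\Psi(x,4s)\le C(S_0+s/t_1).$$
Since $\kappa r\le\sqrt{\Lambda/t_1}$, we obtain
$$\sqrt{t_1}\,|\nabla q|(\cdot,0)\le C_4(S_0+\sqrt\Lambda).$$
By (2.2), (2.11) and (2.13), statement $(*)$ applies to $\sqrt{t_1}|\nabla q|-C_4(S+\sqrt\Lambda)$ on $B_5\times[0,t_1]$. Therefore
$$t_1|\nabla q|^2(\cdot,t_1)\le C\Lambda\quad\text{on }B_6.\tag{2.14}$$

*Step 5: the interior estimate.* On $B_6\times[t_1,2t_1]$ let $\vartheta=(t-t_1)/t_1$ and
$$V=t_1\vartheta^2\big(\mathcal R+2\Gamma|\nabla h|^2\big)+2\Gamma t_1|\nabla q|^2+2\Gamma h^2.$$
We have $\Box h^2=-2|\nabla h|^2$ and $\|u_{\alpha\bar\beta}\|^2\le2\|h_{\alpha\bar\beta}\|^2+2\|q_{\alpha\bar\beta}\|^2$. So (2.2) and (2.6) give
$$\Box V\le2\vartheta\mathcal R+t_1\vartheta^2\big(|\mathrm{Ric}|^2-\Gamma\|u_{\alpha\bar\beta}\|^2\big)\le2\vartheta\mathcal R-t_1\vartheta^2\mathcal R^2+\frac C{t_1}\le\frac C{t_1}.$$
By (2.14), $V\le C\Lambda$ at $t_1$. By (2.3) and (2.13), $V\le Ca^3$ throughout. Applying $(*)$ to $V-C\Lambda-C\vartheta$, we find $t_1Q\le V\le C\Lambda$ on $B_7$ at time $2t_1$. As $t_1$ was arbitrary,
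$$Q(x,t)\le C\Lambda/t\quad\text{whenever }0<t\le\tau\text{ and }d_0(x)\le R-C_5\sqrt{at}.\tag{2.15}$$

*Step 6: the estimate near the boundary.* Take the region $\mathcal Q$ of Step 1, and restrict it to $[ct_*,t_*]$, where $c<1$ and $(C_1+C_5)\sqrt c\le A$. Its base lies in the region covered by (2.15). By (2.7) and (2.10), Lemma 2.2 applies to
$$v=Q-C\Lambda/t_*-\Gamma\kappa_1^2t$$
with $\Theta=Ca$. It gives $v\le C\lambda^2b$. At $t=t_*$ we have $\Lambda/t_*=e^{-L}\lambda^2$ and $\kappa_1^2t_*\le1/t_*$. So (2.9) follows from (2.7) and (2.8). ∎

*Proof of Theorem 2.1.* Fix $L$ with $2C_*e^{-L}\le\frac1{10}$. Every admissible pair then satisfies
$$|Rm|+|\nabla u|^2\le\lambda^2/10\quad\text{where }D\le R-L/\lambda.\tag{2.16}$$
The construction in Lemma 2.1, applied to a large rescaling of $(g_0,u_0)$, gives an admissible pair on $\mathcal P(r,\tau_0)$ for some $\tau_0>0$.

Suppose that a pair is admissible on $\mathcal P(R,\tau)$. Put
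$$R'=R-\frac{L+2}{\lambda(\tau)},\qquad\tau'=\min\{T,(1+\mu/a)\tau\},\qquad E=\{D(\cdot,\tau)\le R'\}.$$
By (2.16), Lemma 2.1 applies at time $\tau$ after rescaling by $\lambda(\tau)^2$. It extends the solution near $E$ up to time $\tau'$, with the bound (2.3). Away from $E$ we interpolate with $g(\tau)$ by a cut-off.

As in (2.4), the distance from $o$ to $\partial E$ decreases at a rate at most $C_0\lambda<A\lambda$. Hence $\{D(\cdot,t)\le R'\}\subset E$ for $\tau\le t\le\tau'$, and the new pair is admissible on $\mathcal P(R',\tau')$.

We reach time $T$ after finitely many steps. If $\tau_n$ are the successive times, the total loss of radius is
$$\sum_n(L+2)\sqrt{\tau_n/a}\le C\sqrt{aT}\le r/10,$$
provided $\epsilon_0$ is small. So for every $r\ge r_0$ there is an admissible pair on $\mathcal P_r:=\mathcal P(\frac9{10}r,T)$.

If $r\ge2r_0$, the same pair is admissible on $\mathcal P_{r/2}$, with the value of $a$ belonging to $r/2$. Indeed, $a(r/2)\ge a(r)/4$, and $\mathcal P_{r/2}\subset\{d_t\le r/2\}$ lies well inside the region of (2.16). So Lemma 2.1 gives (2.3) on $\mathcal P_{r/2}$.

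Let $r_j=2^jr_0$, and let $(g_j,u_j)$ be admissible on $\mathcal P_{r_j}$. It is then admissible on $\mathcal P_{r_n}$ for all $n\le j$. On $B_0(o,r_n/2)\times(0,T]$, Lemma 2.3 gives
$$|Rm(g_j)|\le C(1+\kappa r_n^2)/t,\qquad d_t\ge d_0-r_n/4,\qquad\ell\le C/r_j^2.\tag{2.17}$$
Repeat Step 6 on $\mathcal P_{r_n}$, starting at time $0$ and with $\sup_{B_0(o,r_n)}Q(\cdot,0)$ in place of $C\Lambda/t_*$. This bounds the curvature on $B_0(o,r_n/2)\times[0,T]$ independently of $j$.

By Shi's local estimates, a subsequence of $g_j$ converges smoothly on compact subsets of $M\times[0,T]$ to a solution of (0.1). By (2.17), the limit has nonnegative bisectional curvature and satisfies the stated bound. At each time, every path from $o$ which leaves $B_0(o,r_n/2)$ has length at least $r_n/4$. So the limit is complete. ∎

## §3 Uniqueness and estimates of the volume element

Let $g(t)$, $0\le t\le T$, be any complete solution. By B.-L. Chen's theorem [Ch], every complete Ricci flow preserves nonnegative scalar curvature. So $F_t=-\mathcal R\le0$. The potential $\varphi=\int_0^tF\,dt'$ is therefore concave in $t$, and
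$$\omega(t)=\omega_0-t\,\mathrm{Ric}_0+i\partial\bar\partial\varphi,\qquad tF\le\varphi\le0.\tag{3.1}$$
Call a smooth function $\psi$ a *subsolution* if $\psi(\cdot,0)\le0$ and
$$\omega_\psi:=\omega_0-t\,\mathrm{Ric}_0+i\partial\bar\partial\psi>0,\qquad\psi_t\le\log(\omega_\psi^m/\omega_0^m).$$

**Lemma 3.1.** (i) *For all $s>0$, $-\varphi(x,t)\ge t\Psi(x,s)-ms$.*

(ii) *Suppose that $\kappa_1T\le\frac12$ in Lemma 1.2. If $\psi$ is a subsolution and $\psi-\varphi\le o(d_0^2)$ uniformly in $t$, then $\psi\le\varphi$. Moreover,*
$$-\varphi(x,t)\le t\Psi(x,\sigma(x))+m\kappa_1t^2.\tag{3.2}$$

*Proof.* For fixed $t$, the trace of (3.1) shows that $ms-\varphi$ is a nonnegative supersolution of $(\partial_s-\Delta_0)f=t\mathcal R_0$. This proves (i).

For (ii), we first show that $f=tu_0-\varphi$ is bounded above. By (1.6), $\omega_{tu_0}\ge\omega_0/2$. The inequality of arithmetic and geometric means gives
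$$\Box f=u_0-F+m-\operatorname{tr}_\omega\omega_{tu_0}\le m-F-\tfrac m2e^{-F/m}\le C_1^2-F^2,$$
with $C_1=C_1(m)$. By (3.1), $f\le-TF$. Hence $\Box f\le C_1^2-(f/T)^2$ where $f\ge0$.

Completeness and compactness of $[0,T]$ make $d_t$ continuous and proper on $M\times[0,T]$. By [P, Lemma 8.3(a)], $\Box d_t\ge-C'$ in the barrier sense where $d_t\ge1$. Here $C'$ depends on the curvature of the solution near $o$.

Let $\zeta$ be smooth and nondecreasing on $[0,1)$, equal to $1$ on $[0,\frac12]$ and to $(1-\xi)^{-2}$ near $\xi=1$. Then $\zeta''\le C\zeta^2$. For large $R$, the function
$$\bar f=C_1T+T\zeta\big((d_t+C't)/R\big)$$
satisfies $\Box\bar f\ge-CT\zeta^2/R^2>C_1^2-(\bar f/T)^2$. It blows up on the lateral boundary of its domain, so $f\le\bar f$. Letting $R\to\infty$ gives $f\le CT$.

For small $c$, the function $\psi_1=tu_0-c\sigma-2mt$ is a subsolution, and $\psi_1-\varphi\le CT-cd_0^2$. By concavity of $\log\det$, the function $(1-\epsilon)\psi+\epsilon\psi_1$ is a subsolution for $0<\epsilon<1$. Its difference with $\varphi$ tends to $-\infty$ at spatial infinity. So it lies below $\varphi$ by the ordinary maximum principle. Let $\epsilon\to0$.

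Finally, (3.2) is the case $\psi=tu_0-m\kappa_1t^2$. This is a subsolution because $\log(1-\xi)\ge-2\xi$ on $[0,\frac12]$. ∎

*Proof of Theorem 0.1(a).* By (1.3) and (1.5),
$$k^*(x,r)\le C\max\mathcal R_N+C_o(1+d_0(x)+r)/r^2.\tag{3.3}$$
Suppose first that $T\max\mathcal R_N$ is smaller than a suitable dimensional constant. By (3.3), Lemma 3.1(ii) applies with any point $x$ as base point, and with a radius $r(x)$ such that $r(x)^2=O(1+d_0(x))$.

Let $\varphi$ and $\bar\varphi$ be the potentials of two complete solutions on $[0,T]$. Apply (3.2) with base point $x$ to $\varphi$, and Lemma 3.1(i) with the same value of $s$ to $\bar\varphi$. The terms in $\Psi$ cancel, and
$$\bar\varphi(x,t)-\varphi(x,t)\le C(r(x)^2+T)=O(1+d_0(x)).$$
Lemma 3.1(ii) now gives $\bar\varphi\le\varphi$. By symmetry the two solutions agree.

If $N$ is a point, this holds for all $T$. Also $k^*(o,r)\to0$, so Theorem 2.1 gives solutions on all intervals $[0,T]$. They fit together by uniqueness.

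In general, take on $\widetilde M$ the product of the flow on $N$ with the flow just obtained on $M'$. It is complete on $[0,T_*)$, and its bisectional curvature is nonnegative by [M]. The short time uniqueness proved above can be restarted at each $t<T_*$. So every complete solution on $\widetilde M$ agrees with the product. No such solution extends to time $T_*$, because the flow on $N$ does not. By uniqueness the product is invariant under deck transformations, so it descends to $M$. Lifting solutions from $M$ to $\widetilde M$ proves the uniqueness on $M$. ∎

**Theorem 3.1.** *There are $\epsilon$ and $C$, depending only on $m$, such that the following hold for $0<t<T_*$.*

(a) *If $r^2\le t$, or if $tk(x,r)\ge C$, then*
$$-F(x,t)\ge C^{-1}\int_0^rsk(x,s)\,ds.$$

(b) *If $r^2\ge t$ and $tk^*(x,r)\le\epsilon$, then*
$$-F(x,t)\le C\int_0^rsk(x,s)\,ds+Cr^2k^*(x,r),\qquad t\,\mathcal R(x,t)\le C\big(1+r^2k^*(x,r)\big).$$

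*Proof.* The case $r^2\le t$ of (a) is the argument of [N-T1]. Since $\mathrm{Ric}\ge0$ and $g(t)\le g_0$, we have $(\partial_t-\Delta_0)(-F)\ge\mathcal R_0$. So $-F(x,t)\ge\Psi(x,t)$.

Suppose instead that $tk(x,r)\ge C$, with $C$ large. Lemma 1.1(iii) and (1.3) give
$$\Psi(x,2r^2)\ge cr^2k(x,r)\ge4mr^2/t.$$
Then (3.1) and Lemma 3.1(i) give $-F(x,t)\ge\frac12\Psi(x,2r^2)$. In both cases (a) follows from Lemma 1.1(i).

For (b), take $o=x$, $r_0=r$ and $T=2t$. Theorem 2.1 and uniqueness show that $2t<T_*$, and they give the bound on $\mathcal R$. Since $-F$ is nonnegative and nondecreasing, (3.2) gives
$$-F(x,t)\le-\varphi(x,2t)/t\le2\Psi(x,Cr^2)+Ctk^*(x,r).$$
Now use Lemma 1.1(i). ∎

*Proof of Theorem 0.1(b).* If $\sqrt t<\rho(x,t)<\infty$, then continuity gives $tk(x,\rho)=tk^*(x,\rho)=1$. If $\rho(x,t)=\infty$, then $tk(x,r)>1$ for arbitrarily large $r$, and $I(x,t)=\infty$. So the lower bound follows from Theorem 3.1(a).

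For the upper bounds we may assume that $r=\rho(x,t/\epsilon)$ is finite. Theorem 3.1(b) gives the curvature estimate at once. It remains to bound $r^2k^*(x,r)$.

If $r^2=t/\epsilon$, then $r^2k^*(x,r)\le1$. Otherwise, volume comparison gives $k(x,s)\ge4^{-m}\epsilon/t$ for $r\le s\le2r$. Then $\rho(x,Ct)\ge2r$, and
$$r^2k^*(x,r)\le C\int_r^{2r}sk(x,s)\,ds\le CI(x,Ct).$$
This completes the proof. ∎

**Remark 3.1.** Theorem 3.1 contains (0.3). If $k(x,s)\le k(s)$ for all $x$, a covering argument gives $r^2k^*(x,r)\le C\int_0^rsk(s)\,ds$. Take $r^2=t(1-\mathfrak m(t))$. Then either (b) applies at every $x$, or this integral already exceeds $c(1-\mathfrak m(t))$.

Theorem 1.3 of [N-T1] bounds the curvature uniformly in time when $\int_0^\infty k(x,r)\,dr$ is bounded. The exact condition is the following.

**Corollary 3.1.** *If $k(x,r)\le C_1/r$ for all $x$ and $r$, then $T_*=\infty$ and $\mathcal R\le C(C_1^2+1/t)$. Conversely, if $\mathcal R\le C_1^2$ on $M\times[0,\infty)$, then $k(x,r)\le CC_1/r$ for all $x$ and $r$.*

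*Proof.* In the first case $T_*=\infty$ by Theorem 2.1, and $\rho(x,t)\le\sqrt t+C_1t$. So Theorem 0.1(b) gives the bound. In the second case Lemma 3.1(i) gives
$$r^2k(x,r)\le C\Psi(x,2r^2)\le C(C_1^2t+r^2/t).$$
Take $t=r/C_1$. ∎

**Corollary 3.2.** *Each noncompact nonflat irreducible factor of $\widetilde M$ carries a complete Kähler metric of strictly positive bisectional curvature. Consequently, granting the main theorem of [O], $\widetilde M$ is biholomorphic to the product of a complex Euclidean space and a compact Hermitian symmetric space.*

*Proof.* Consider such a factor, of dimension $n$. It is not Ricci flat, since it is nonflat with nonnegative bisectional curvature. By Myers' theorem it is not symmetric. So its holonomy group is $U(n)$, by Berger's theorem. Run the complete flow on it. By the Ambrose-Singer theorem the holonomy is still $U(n)$ for small $t>0$. Also $\mathcal R>0$ for $t>0$, by the strong maximum principle.

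We now follow Gu [G]. Regard $\phi(X,Y)=R_{X\bar XY\bar Y}\ge0$ as a function on the bundle of pairs of $(1,0)$-vectors. In an evolving unitary frame, with the horizontal Laplacian,
$$\Box\phi\ge\sum_{p,q}\big(R_{X\bar Xp\bar q}R_{q\bar pY\bar Y}-|R_{X\bar pY\bar q}|^2\big).$$
Let $-e\le0$ be the smaller of $0$ and the least eigenvalue of the Hessian of $\phi$ along the fibers. Averaging the second variations in the directions $(V,W)$ and $(iV,-iW)$ gives
$$R_{V\bar VY\bar Y}+R_{X\bar XW\bar W}+2\operatorname{Re}R_{X\bar VY\bar W}+e(|V|^2+|W|^2)\ge0.$$
Mok's trace inequality [M] for this nonnegative form yields $\Box\phi\ge-C'e$, with $C'$ locally bounded.

This is the hypothesis of the degenerate strong maximum principle of Brendle-Schoen [B-S, Proposition 4]. It shows that for $t>0$ the zero set of $\phi$ is invariant under parallel transport. If $\phi(X,Y)=0$ with $X,Y\ne0$, averaging over $U(n)$ would give $\mathcal R=0$. So the bisectional curvature is positive for small $t>0$.

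The main theorem of [O] states that a connected complete noncompact Kähler manifold with positive bisectional curvature is biholomorphic to $\mathbb C^n$. The compact factors are biholomorphic to Hermitian symmetric spaces by [M]. ∎

## §4 Uniform decay of bounded curvature

The proof of Theorem 0.2 rests on the inequality $i\partial\bar\partial\Psi\ge-\mathrm{Ric}_0$. If $w$ decays too late, this inequality forces Ricci curvature at the end of a long minimal geodesic. The second variation formula allows only very little Ricci curvature along that geodesic.

**Lemma 4.1.** *Suppose that $N$ is a point. Let $j\ge1$, and suppose that the curvature of $g_0$ and its first $j$ covariant derivatives are bounded by a constant depending only on $m$ and $j$. Then*
$$w(x,s)\le C(m,j)\,s^{-\gamma},\qquad\gamma=\frac j{4j+2},$$
*for all $x\in M$ and $s>0$.*

*Proof.* All quantities refer to $g_0$, and constants may depend on $j$. Note that $w\le C$ and $\gamma<\frac14$.

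*Step 1: choice of a point and a scale.* For $D\ge1$, (1.5) shows that
$$s^\gamma w(x,s)e^{-d(o,x)/D}$$
attains its maximum at some $(x_0,s_0)$. It suffices to bound this maximum by $C$ for all large $D$. We may assume that the maximum and $s_0$ are both at least $1$. Then (1.5) gives $s_0^{1-\gamma}\le C_o(2D+\sqrt{s_0})$. So $r=\sqrt{s_0}$ satisfies $r/D\to0$ as $D\to\infty$.

Put $W=w(x_0,s_0)$. By maximality,
$$w(x,s)\le W(s_0/s)^\gamma e^{d(x_0,x)/D}.\tag{4.1}$$
Let $v=\Psi(\cdot,s_0)/(Wr^2)$. By (4.1), (1.1) and Lemma 1.1(ii),
$$0\le v\le\tfrac43e^{d(x_0,\cdot)/D},\qquad|\nabla v|\le\frac Cr\,e^{d(x_0,\cdot)/D},\tag{4.2}$$
$$i\partial\bar\partial v\ge-\frac{\mathrm{Ric}}{Wr^2},\qquad|\Delta v|\le\frac C{Wr^2}.\tag{4.3}$$

*Step 2: $v$ oscillates at scale $r$.* The semigroup property and (4.1) give
$$s_0\int_M\partial_sH(x_0,y,s_0)\,v(y)\,dV=\frac{w(x_0,2s_0)-w(x_0,s_0)}W\le2^{-\gamma}-1.$$
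Since $\int\partial_sH\,dV=0$, (1.1) implies
$$\int_M H(x_0,y,2s_0)\,|v(y)-v(x_0)|\,dV\ge c.$$
By (4.2) and $r\le D$, the part of this integral outside $B(x_0,C_1r)$ is at most $c/2$ if $C_1$ is large. Hence there are $p,q\in B(x_0,C_1r)$, one of them equal to $x_0$, with
$$v(q)-v(p)\ge c_1>0.$$

*Step 3: a two-point maximum.* In the region where $e^{d(x_0,\cdot)/D}\le\frac32$, (4.2) gives $v\le2$ and $|\nabla v|\le C/r$. Choose $0<\xi_0<1$ so that $v$ changes by at most $c_1/4$ along any path of length $\xi_0r$ in this region. Let
$$\phi(\xi)=\epsilon\log\log(e\xi/\xi_0)\qquad(\xi\ge\xi_0),$$
with $\epsilon>0$ so small that $\phi(C_1)\le c_1/4$. Choose $A>C_1$ with $\phi(A)\ge2$ and $2C_1^2/A^2\le c_1/4$. These choices depend only on $m$ and $j$, and
$$\phi'\ge c,\qquad\phi''+\phi'/\xi\le-c\quad\text{on }[\xi_0,A].\tag{4.4}$$

Take $D$ so large that $e^{3Ar/D}\le\frac32$. Consider
$$G(x,y)=v(y)-v(x)-\phi\Big(\frac{d(x,y)}r\Big)-\frac{2d^2(x_0,x)}{A^2r^2}$$
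on the compact set where $d(x_0,x)\le Ar$ and $\xi_0r\le d(x,y)\le Ar$. The pair $(p,q)$ belongs to this set, and $G(p,q)\ge c_1/2$. Wherever one of the constraints is an equality, $G\le c_1/4$. So $G$ has an interior maximum at some $(x,y)$.

Let $\alpha:[0,l]\to M$ be a unit speed minimal geodesic from $x$ to $y$, and put $f=\mathrm{Ric}(\alpha',\alpha')\ge0$. Below we replace $d(x,y)$ by the lengths of variations of $\alpha$, and $d^2(x_0,\cdot)$ by a smooth upper barrier. These replacements preserve the maximum, so the cut locus causes no difficulty.

First fix $x$, and move $y$ in a holomorphic disc tangent to $\alpha'(l)$. Use the variation fields $(\tau/l)\alpha'(\tau)$ and $(\tau/l)J\alpha'(\tau)$. The first variations of length are $1$ and $0$. The two acceleration terms cancel because the disc is holomorphic. Since the holomorphic sectional curvature is nonnegative, the two second variations add up to at most $1/l$.

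So the Laplacian of $v$ on the disc at $y$ is at most $(\phi''+\phi'/\xi)/r^2$, where $\xi=l/r$. By (4.3) and (4.4),
$$f(l)\ge cW.\tag{4.5}$$

Next move both endpoints, using an orthonormal frame of parallel fields along $\alpha$. The first variations of length vanish, and the second variations add up to $-\int_0^lf$. With Laplacian comparison for $d^2(x_0,\cdot)$, we get
$$\frac{\phi'}r\int_0^lf\le C\big(|\Delta v|(x)+|\Delta v|(y)+r^{-2}\big).$$
By (4.3), (4.4) and $W\le C$,
$$\int_0^lf\le\frac C{Wr}.\tag{4.6}$$

*Step 4: conclusion.* We have $|f^{(j)}|\le C$ and $l\ge\xi_0$. Taylor's theorem and the equivalence of norms on polynomials of degree less than $j$ give
$$f(l)\le C\Big(h^{-1}\int_0^lf+h^j\Big)\qquad(0<h\le\xi_0).$$
Take $h=cW^{1/j}$ with $c$ small. Then (4.5) and (4.6) give $W^{2+1/j}\le C/r$. This is $s_0^\gamma W\le C$, as required. ∎

*Proof of Theorem 0.2.* By [Sh] there is $t_0=t_0(m)>0$ such that on $(0,t_0]$ the solution satisfies
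$$\tfrac12g_0\le g(t)\le g_0,\qquad|\nabla^jRm|\le C(m,j)\,t^{-j/2}.$$
Since $\widetilde M$ carries a strictly plurisubharmonic function, it has no compact factor for the metric $g(t_0)$ either.

Choose $j$ with $j/(2j+1)\ge\theta$, and apply Lemma 4.1 and (1.3) to $g(t_0)$. The averages $k_{t_0}$ of its scalar curvature then satisfy $k_{t_0}(x,r)\le Cr^{-\theta}$ for $r\ge1$.

To return to $g_0$, note that
$$\mathcal R_0\le\mathcal R(\cdot,t_0)+\Delta_0F(\cdot,t_0),\qquad|\nabla F(\cdot,t_0)|\le C.$$
Integrating against a cut-off function on $B_0(x,2r)$ gives
$$k(x,r)\le Ck_{t_0}(x,2r)+C/r.$$
Together with $k\le1$, this proves the first estimate.

It follows that $\rho(x,t)\le Ct^{1/\theta}$ for $t\ge t_0$. Theorem 0.1(b) then gives $\mathcal R(x,t)\le Ct^{2/\theta-2}$ for $t\ge t_0$. For $t\le t_0$, Shi's bound applies. ∎
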